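\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\tS}{\tilde{\mathcal S}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cl}[1]{\llbracket #1\rrbracket}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title[Homoclinic and Non-contractible Orbits]{Homoclinic Orbits and the
Growth of Non-contractible Periodic Orbits in Hamiltonian Dynamics}
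\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We examine how much dynamics is forced by one non-contractible periodic orbit
of a Hamiltonian diffeomorphism of a closed weakly monotone symplectic
manifold. In every dimension and for every fundamental group, we prove that a
hyperbolic non-contractible orbit has a homoclinic orbit for almost every
value of the parameter in a natural family of perturbations. Consequently, on
a $C^\infty$-open and dense subset of the Hamiltonians with a non-contractible
periodic orbit, the topological entropy is positive and the number of simple
non-contractible orbits grows exponentially. For an individual Hamiltonian on
a toroidally monotone manifold, under the Euler characteristic condition of
Ginzburg and G\"urel, we find linearly many $k$-periodic orbits for every $k$,
whatever the non-trivial homotopy class. The proofs rest on a homotopy from
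the loop rotation operator to the identity whose energy is bounded
independently of the period.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Hamiltonian diffeomorphism of a closed symplectic manifold can have no
non-contractible periodic orbits at all, but one such orbit tends to bring
many others with it. Here we show that typically it brings a horseshoe. We
also estimate the number of orbits it forces when nothing is perturbed.

This line of work began with G\"urel's theorem for atoroidal manifolds,
\cite{Gu}. Ginzburg and G\"urel obtained infinitely many simple
non-contractible orbits on toroidally (negative) monotone manifolds from a
hyperbolic orbit, \cite[Thm.\ 2.1]{GG}, or from the non-vanishing of an Euler
characteristic, \cite[Thm.\ 2.2]{GG}. They also obtained infinitely many
$C^\infty$-generically, from an orbit whose class has infinite order,
\cite[Thm.\ 2.7]{GG}. Orita treated further manifolds in \cite{Or}. The most
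general theorem to date is due to Sugimoto, \cite{Su}, in the weakly monotone
case and to Bai, Shelukhin, Wilkins and Xu, \cite{BSWX}, for all closed
manifolds. It starts from an orbit with non-zero local Floer homology and
non-torsion homology class, and gives for each large prime $p$ a simple orbit
whose period is $p$ or the next prime. The resulting lower bound for the number
of simple orbits of period at most $k$ is of order $k/\ln k$.

Our main result, Theorem \ref{thm:homoclinic}, strengthens the conclusion for
a hyperbolic orbit: for almost every member of a one-parameter family of
perturbations, the orbit has a homoclinic orbit. Generic exponential growth
follows (Theorem \ref{thm:generic}). Theorem \ref{thm:linear} needs no
perturbation and improves \cite[Thm.\ 2.2]{GG} from one orbit for each pair of
consecutive primes to linearly many orbits for every period. In all three
theorems the homotopy class only has to be non-trivial.

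Whether hyperbolic periodic points generically have homoclinic points is a
question going back to Poincar\'e. The answer is affirmative in the
$C^1$-topology, \cite{Ta,Xi}, and in higher regularity for Hamiltonian
diffeomorphisms of surfaces, \cite{Pi,Ol,LS}. Homoclinic orbits have also been
found variationally for special classes of Hamiltonians; see, e.g.,
\cite{CS,Be}. We know of no earlier $C^\infty$-generic result for arbitrary
hyperbolic non-contractible orbits above dimension two.

Three ideas enter the proofs. The first concerns the loop rotation operator on
the Floer complex of the $k$th iterate, studied by Polterovich and Shelukhin in
\cite{PS}. We construct a homotopy from this operator to the identity which
raises the action by at most the Hofer norm of $H$, regardless of $k$. With
coefficients in the group ring of $\pi_1(M)$, the operator visibly differs from
the identity on a non-contractible orbit. The second is a Floer theoretic
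form of Struwe's monotonicity trick, \cite{St}, which converts this action
bound into a bound on the time a periodic orbit spends away from the
hyperbolic one. The third, used for Theorem \ref{thm:linear}, is a supertrace
computation. It combines that of \c{C}ineli and Ginzburg, \cite{CG}, with the
trace used by Stallings to prove Gottlieb's theorem, \cite{Sta}.

Section \ref{sec:results} contains the statements and examples. The homotopy
is constructed in Section \ref{sec:rotation}, and the theorems are proved in
Section \ref{sec:proofs}.

\section{Main results}
\label{sec:results}

\subsection{Conventions and notation}
Throughout, $(M^{2n},\omega)$ is closed, connected and \emph{weakly monotone}.
This means that $[\omega]$ is a non-negative multiple of $c_1=c_1(TM)$ on
$\pi_2(M)$, or $c_1$ vanishes on $\pi_2(M)$, or the minimal Chern number is at
least $n-2$. Let $\HH=C^\infty(S^1\times M)$, where $S^1=\R/\Z$, with the
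$C^\infty$-topology. For $H\in\HH$ we set $i_{X_H}\omega=-dH$, denote the
time-one map by $\varphi_H$, and write
\[
\|H\|=\int_0^1\big(\max_M H_t-\min_M H_t\big)\,dt .
\]

A $k$-periodic orbit is a solution $z\colon\R/k\Z\to M$ of $\dot z=X_{H_t}(z)$.
It is \emph{simple} if it is not an iterate of an orbit of smaller period. Its
\emph{shifts} are the orbits $z(\cdot+j)$, $j\in\Z$; when counting orbits we
identify an orbit with its shifts. We write $\cl{z}$ for the free homotopy
class of $z$, $[z]$ for its class in $H_1(M;\Z)/\Tor$, and $\PP_k(H,\ff)$ for
the set of $k$-periodic orbits in a free homotopy class $\ff$. The parity of
the Conley--Zehnder index $\mu(z)$ of a non-degenerate orbit does not depend on
a trivialization, and we call it the \emph{parity} of $z$.

Any orbit $z$ traces a trajectory $\hat z=\{(t,z(t))\}$ of the suspended flow
on $S^1\times M$. Let $x$ be a hyperbolic periodic orbit. An \emph{isolating
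neighborhood} of $x$ is a compact neighborhood of $\hat x$ containing no other
complete trajectory; every sufficiently small compact neighborhood is
isolating. An orbit $\gamma\colon\R\to M$ is \emph{homoclinic} to $x$ if
$\hat\gamma\neq\hat x$ and $\hat\gamma$ tends to $\hat x$ in both time
directions. It is \emph{transverse} if the stable and unstable manifolds of
$\hat x$ meet transversely along it.

For Theorem \ref{thm:linear} we recall some notions from \cite{GG}. Suppose
that $M$ is \emph{toroidally monotone or negative monotone}, i.e., for some
$\lambda\in\R$ the class $[\omega]-\lambda c_1$ vanishes on all tori. Fix a
loop in $\ff$ and a trivialization of $TM$ along it, and use their $k$-fold
covers as reference data for $\PP_k(H,\ff^k)$. The \emph{augmented action} of
$z\in\PP_k(H,\ff^k)$ is
\[
\tA_H(z)=-\int_\Pi\omega+\int_0^kH_t(z(t))\,dt-\frac{\lambda}{2}\Delta_H(z,\Pi),
\]
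where $\Pi$ is a cylinder from the reference loop to $z$ and $\Delta_H$ is the
mean index. It does not depend on $\Pi$, is invariant under shifts and is
continuous in $(H,z)$. Moreover, $\tA_H(y^k)=k\tA_H(y)$ for $y\in\PP_1(H,\ff)$.
Let $\tS(H,\ff)$ be the compact set $\tA_H(\PP_1(H,\ff))$. For an interval $I$
with end points outside this set, $\chi(H,I,\ff)$ is the total fixed point index
of the orbits in $\PP_1(H,\ff)$ with augmented action in $I$. It is unchanged by
small perturbations of $H$.

\subsection{Results}
We begin with the existence of homoclinic orbits.

\begin{Theorem}
\label{thm:homoclinic}
Let $x$ be a simple hyperbolic periodic orbit of $H$ which is non-contractible
or has period greater than one. Let $f\in\HH$ be a non-negative function whose
zero set is an isolating neighborhood of $x$, and set $H_\eps=H+\eps f$.

Then, for almost every $\eps\in\R$, the Hamiltonian $H_\eps$ has an orbit
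homoclinic to $x$, and $\hat x$ lies in the closure of the union of the other
periodic trajectories of $H_\eps$ with classes in $\{\cl{x}^l\mid l\in\N\}$.
Moreover, every interval $[\eps_-,\eps_+]$ contains a value $\eps$ for which
there is a homoclinic orbit $\gamma$ with
\[
\int_\R f_t(\gamma(t))\,dt\leq \frac{2C}{\eps_+-\eps_-},\qquad
\text{where } C=\max_{[\eps_-,\eps_+]}\|H_\eps\| .
\]
\end{Theorem}

In contrast with \cite[Thm.\ 2.1]{GG}, nothing is assumed about toroidal
monotonicity, the minimal toroidal Chern number or the powers of $\cl{x}$. The
price is an exceptional set of parameters, which cannot be avoided; see Example
\ref{ex:pendulum}.

\begin{Theorem}
\label{thm:generic}
\leavevmode
\begin{itemize}
\item[(i)] For $H$ in a residual subset of $\HH$, every simple hyperbolic
  periodic orbit which is non-contractible or has period greater than one has a
  transverse homoclinic orbit.
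\item[(ii)] The set of Hamiltonians with a non-contractible periodic orbit,
  possibly degenerate, has a dense subset $\mathcal U$ which is open in $\HH$
  and has the following property. For $H\in\mathcal U$, the map $\varphi_H$ has
  positive topological entropy, and for some $c>0$ and all large $k$ there are
  at least $e^{ck}$ simple non-contractible orbits of period at most $k$.
\item[(iii)] For $H$ in an open and dense subset of the Hamiltonians with a
  hyperbolic one-periodic orbit $x$ such that $[x]\neq0$, there are at least
  $e^{ck}$ simple non-contractible orbits of period exactly $k$, for some $c>0$
  and every large $k$.
\end{itemize}
\end{Theorem}

Thus the residual set of \cite[Thm.\ 2.7]{GG} is replaced by an open and dense
one, and infinitely many orbits by exponentially many. On the other hand, we do
not claim that the orbits in (ii) and (iii) lie in the powers of the original
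class.

\begin{Remark}
\label{rmk:entropy}
The proof also shows that any Hamiltonian with a periodic point which is not
fixed is a limit of Hamiltonians with a transverse homoclinic orbit. Hence
positive entropy holds on an open and dense subset of all of $\HH$ whenever a
generic Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.
This is the case for a large class of manifolds; see \cite{GG:generic,BSWX}.
\end{Remark}

The last theorem applies to a given Hamiltonian, which may be degenerate and
have infinitely many one-periodic orbits.

\begin{Theorem}
\label{thm:linear}
Assume that $M$ is toroidally monotone or negative monotone, and let $\ff\neq1$.
Suppose that $\chi(H,I,\ff)\neq0$ for a bounded interval $I$ whose end points
are at distance at least $r>0$ from $\tS(H,\ff)$. Set
$L=\|H\|+|\lambda|(n+\frac12)$. Then, for every $k\in\N$, the set
$\PP_k(H,\ff^k)$ contains at least
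\[
\frac{2r}{L}\,k-1
\]
orbits with pairwise distinct augmented actions, none of which is an iterate of
an orbit in $\PP_1(H,\ff)$.
\end{Theorem}

Let us compare this with \cite[Thm.\ 2.2]{GG}. There it is assumed in addition
that $[\ff]\neq0$ and the homology class $[\ff]$ contains finitely many
one-periodic orbits, or that $\pi_1(M)$ is torsion free and hyperbolic. For a
prime $k=p$, a non-simple orbit from Theorem \ref{thm:linear} is an iterate of a
one-periodic orbit in a class $\mathfrak g\neq\ff$ with $\mathfrak g^p=\ff^p$.
In the first case there are boundedly many of these. In the second there are
none, since roots are unique. So in both cases every large prime $p$ is itself
the period of at least $\mathit{const}\cdot p$ simple orbits in $\ff^p$, and the
growth bound $k/\ln k$ becomes $k^2/\ln k$. For related results on action
spectra of surface maps, see \cite{ACPS}.

\begin{Example}
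\label{ex:pendulum}
Let $M$ be a surface of genus at least two. Take an embedded annulus with
essential core $\ff$ and coordinates $(y,\vartheta)$, $\vartheta\in S^1$, in
which $\omega=dy\wedge d\vartheta$. Let $h(y)$ be compactly supported, with
$h'=1$ at exactly two points, near which $h$ is quadratic and $h''\neq0$. Let
$\beta(y)$ be a cut-off function equal to one near these points and supported
where $h$ is quadratic. For a small $\delta>0$, set
\[
H_t=h(y)+\delta\beta(y)\cos 2\pi l(\vartheta-t).
\]
In the coordinates $(y,\vartheta-t)$ the flow is autonomous, and it is a
pendulum near each of the two points. Its entropy is zero.

For $l=1$ there are four one-periodic orbits in $\ff$. They are non-degenerate
with distinct actions, and two are hyperbolic. The period of the pendulum is
monotone, so the other orbits in $\PP_k(H,\ff^k)$ fill $O(k)$ circles. Hence the
linear bound on the number of action values in Theorem \ref{thm:linear} has the
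optimal order, and the entropy statement of Theorem \ref{thm:generic} requires a
perturbation. For $l=2$ the separatrices of a hyperbolic orbit end at a
different one. Hence ``almost every'' cannot be replaced by ``every'' in Theorem
\ref{thm:homoclinic}.
\end{Example}

\begin{Remark}
Weak monotonicity is used only to define the counts of Section
\ref{sec:rotation}. We expect that virtual cycles over $\mathbb Q$ would remove
it, but we do not carry this out. We also leave open whether Theorem
\ref{thm:homoclinic} holds for all contractible one-periodic orbits, and whether
the orbits in Theorem \ref{thm:linear} can be taken simple when $k$ is composite.
\end{Remark}

\section{The loop rotation operator}
\label{sec:rotation}

In this section the period $k$ is fixed, as is a free homotopy class containing
all orbits under consideration.

\subsection{Preliminaries: Floer data}
Let $Z=\R\times\R/k\Z$, with coordinates $(s,t)$ and standard complex structure
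$j_0$. Let $G^\pm$ be Hamiltonians of period $k$ in time. A \emph{datum} from
$G^-$ to $G^+$ consists of a complex structure $j$ on $Z$ and a form
$K=A\,ds+B\,dt$ with $A,B\in C^\infty(Z\times M)$. We require $(j,K)$ to equal
$(j_0,G^-dt)$ for $s\leq0$ and $(j_0,G^+dt)$ for $s\geq1$. The \emph{trivial
datum} of $G$ is $(j_0,G\,dt)$.

Fix a generic compatible almost complex structure $J$ on $M$. A \emph{solution}
of a datum is a map $u\colon Z\to M$ with $(du-X_K)^{0,1}=0$ and finite energy
$E(u)=\frac12\int|du-X_K|^2$. If $u$ tends to orbits $z_\pm$ as $s\to\pm\infty$,
its action drop is
\[
e(u)=\int_Zu^*\omega+\int_0^kG^-_t(z_-(t))\,dt-\int_0^kG^+_t(z_+(t))\,dt .
\]
The usual energy identity, valid for any $j$, reads
\begin{equation}
\label{eq:energy}
E(u)=e(u)+\int_ZR(s,t,u(s,t))\,ds\,dt,\qquad
R=\p_sB-\p_tA+\omega(X_A,X_B).
\end{equation}
We call $R$ the \emph{curvature} of the datum.

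Let $\Lambda$ be the ring of series $\sum a_iT^{e_i}$ with $a_i\in\Z[\pi_1(M)]$
and real \emph{exponents} $e_i\to+\infty$. Join the base point of $M$ to $z(0)$
by a path, for each orbit $z$. Then the path $u(\cdot,0)$ defines an element
$[u]\in\pi_1(M)$. To \emph{count} a set of rigid solutions is to form the matrix
over $\Lambda$ whose $(z_-,z_+)$-entry is $\sum\pm[u]T^{e(u)}$. The signs come
from the orientation lines of the orbits, \cite{FH}. Matrix multiplication
corresponds to concatenating solutions from left to right.

We use the following standard facts; see \cite{HS,MS}, and \cite{BH,OP} for
non-contractible orbits and for group ring coefficients. Hamiltonians, data and
paths of data become \emph{regular} after arbitrarily $C^\infty$-small
perturbations of the Hamiltonian terms, and then:
\begin{itemize}
\item The Floer trajectories of index one, modulo translation, are counted by a
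  matrix $D$. It reverses parity and has positive exponents.
\item The index zero solutions of a datum are counted by a parity preserving
  matrix $\Phi$ with $D\Phi=\Phi D$. For a trivial datum, $\Phi$ is the identity
  matrix $\mathbf 1$.
\item The solutions of index $-1$ along a path of data with fixed $G^\pm$ are
  counted by a parity reversing matrix $Q$ with $\Phi_1-\Phi_0=DQ+QD$.
\end{itemize}
We also need the familiar description of solutions with small energy.

\begin{Lemma}
\label{lem:small}
Let $G$ be a possibly degenerate Hamiltonian and let $\kappa>0$. There is
$\eta>0$ such that the following holds for all data sufficiently close to the
trivial datum of $G$.
\begin{itemize}
\item[(a)] If $E(u)<\eta$, then each loop $u(s,\cdot)$ is within distance
  $\kappa$ of a $k$-periodic orbit of $G$.
\item[(b)] If $z$ is a non-degenerate orbit of $G$ and $\kappa$ is small, then
  exactly one solution has all its loops within distance $\kappa$ of $z$. It is
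  regular, has index zero and has the sign of the constant solution $z$.
\end{itemize}
\end{Lemma}

\begin{proof}
If (a) failed, we would have data tending to the trivial one and solutions with
$E\to0$, each with a loop violating the assertion. Translate these loops to
$s=0$. No bubbles can form, so a subsequence converges on compact sets to a
Floer trajectory of $G$ with zero energy, i.e., to a periodic orbit. This is a
contradiction. Part (b) is the implicit function theorem at the constant
solution, where the linearized operator is invertible.
\end{proof}

\subsection{Rotation and its homotopy to the identity}
Fix a smooth non-decreasing function $\rho$ equal to $0$ for $s\leq0$ and to $1$
for $s\geq1$, and set $\psi(s,t)=(s,t+\rho(s))$. If $G$ has period \emph{one} in
time, then $\psi^*(j_0,G\,dt)$ is a datum from $G$ to $G$, which we call the
\emph{rotation datum}. Its curvature vanishes, and its solutions are the maps
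$w\circ\psi$, where $w$ is a Floer trajectory. Those of zero energy are the
\emph{rotation solutions}
\[
u(s,t)=z(t+\rho(s)),
\]
which go from an orbit $z$ to its shift $z(\cdot+1)$. After pulling back by
$\psi^{-1}$, Lemma \ref{lem:small} applies to data near the rotation datum, with
rotation solutions in place of constant ones.

A rotation solution returns to $z$ exactly when $z=y^k$ for a one-periodic orbit
$y$. In this case the loop $u(\cdot,0)$ is $y$, so $[u]$ lies in the conjugacy
class $\cl{y}$. This is the only way in which non-contractibility will enter.

\begin{Proposition}
\label{prop:rotation}
Let $G\in\HH$ and $\delta>0$. Let $G'$ be a regular Hamiltonian of period $k$
sufficiently close to $G$, and let $S$ be the matrix of a regular datum from $G'$
to $G'$ sufficiently close to the rotation datum of $G$. Then
\[
S-\mathbf 1=DQ+QD,
\]
where $Q$ reverses parity and all its exponents are at least $-\|G\|-\delta$.
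\end{Proposition}

\begin{proof}
Linear interpolation between the trivial and the rotation data has curvature of
total size proportional to $k$. Instead we pass from one to the other along a
growing arc of the time circle. For $\sigma\colon\R/k\Z\to[0,1]$, set
\[
K_\sigma=\sigma(t)\,G_{t+\rho(s)}\big(dt+\rho'(s)\,ds\big)+(1-\sigma(t))\,G_t\,dt .
\]
Since $G_{t+1}=G_t$, this form equals $G\,dt$ for $s\leq0$ and for $s\geq1$. Its
curvature is
\[
R_\sigma=-\sigma'(t)\rho'(s)\,G_{t+\rho(s)}
+\sigma(1-\sigma)\rho'(s)\,\omega\big(X_{G_{t+\rho(s)}},X_{G_t}\big).
\]
Take the maximum over $M$ of each term and integrate, first in $s$. The positive
and negative parts of $\sigma'$ have equal integrals, so
\[
\int_Z\max_MR_\sigma\leq\tfrac12\operatorname{Var}(\sigma)\,\|G\|
+\mathit{const}(G)\cdot\big|\{0<\sigma<1\}\big| .
\]

Now join $\sigma\equiv0$ to $\sigma\equiv1$ as follows. Raise a narrow bump to
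height one, widen its plateau until only a narrow dip is left, and fill the dip.
Along this path $\operatorname{Var}(\sigma)\leq2$, and the set $\{0<\sigma<1\}$
is as short as we like. So we can arrange that
$\int_Z\max_MR_\sigma\leq\|G\|+\delta/2$.

Joining $j_0$ to $\psi^*j_0$ at the same time, we get a path from the trivial
datum of $G$ to its rotation datum. A small perturbation of it is a regular path
from the trivial datum of $G'$ to the datum defining $S$, with
$\int_Z\max_MR\leq\|G\|+\delta$. By \eqref{eq:energy}, every solution along this
path has $e(u)\geq-\|G\|-\delta$.
\end{proof}

The next fact is needed only for Theorem \ref{thm:linear}. It is the familiar
sign of bad orbits; cf.\ \cite{BM,CG}.

\begin{Lemma}
\label{lem:sign}
Let $y$ be a one-periodic orbit with $y^k$ non-degenerate. The rotation solution
at $y^k$ has sign $(-1)^{\mu(y^k)-\mu(y)}$.
\end{Lemma}

\begin{proof}
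The orientation line of $y^k$ is the determinant line of a Cauchy--Riemann
operator on the plane asymptotic to $y^k$. The sign in question is the one by
which rotation through $2\pi/k$ acts on this line. Take the operator to be the
pull-back under $\zeta\mapsto\zeta^k$ of an operator for $y$. Its index is then a
virtual real representation of $\Z/k\Z$, whose invariant part is the index of the
operator for $y$. Apart from the trivial and the sign representations, the
irreducible real representations are rotations of a plane. Hence the
multiplicity of the sign representation is congruent to $\mu(y^k)-\mu(y)$ modulo
two.
\end{proof}

\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:homoclinic}}
Let $q$ be the period of $x$ and let $W$ be the zero set of $f$. Since $f\geq0$,
the vector fields of all $H_\eps$ agree with $X_H$ on $W$. Fix an interval
$[\eps_-,\eps_+]$, of length $d$, and let $C$ be as in the theorem.

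For $k=lq$, call the $q$ shifts of $x^l$ the \emph{central} orbits. They are
non-degenerate $k$-periodic orbits of every $H_\eps$, and they all have the same
parity. Let $Y_k(\eps)$ be the set of non-central orbits in
$\PP_k(H_\eps,\cl{x}^l)$, and set
\[
m_k(\eps)=\inf_{z\in Y_k(\eps)}\int_0^kf_t(z(t))\,dt\in[0,\infty].
\]
The pairs $(\eps,z)$ with $\eps\in[\eps_-,\eps_+]$ and $z\in Y_k(\eps)$ form a
compact set. Hence $m_k$ is lower semicontinuous, and the infimum is attained
when it is finite. The heart of the proof is the following estimate, which is
uniform in $k$.

\begin{Lemma}
\label{lem:main}
$\displaystyle\int_{\eps_-}^{\eps_+}m_k(\eps)\,d\eps\leq2C$.
\end{Lemma}

Let us first deduce the theorem. By Fatou's lemma, $m=\liminf_{l\to\infty}m_{lq}$
has integral at most $2C$. Thus $m$ is finite almost everywhere, and
$m(\eps)\leq2C/d$ for some $\eps$.

Suppose that $m(\eps)<\infty$. Choose $k_i\to\infty$ and $z_i\in Y_{k_i}(\eps)$
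with $\int_0^{k_i}f_t(z_i(t))\,dt\to m(\eps)$. Since $W$ is isolating, $\hat z_i$
is not contained in $W$. After a shift, $(t_i,z_i(t_i))\notin W$ for some
$t_i\in[0,1]$. A subsequence of the $z_i$ converges on compact intervals to an
orbit $\gamma\colon\R\to M$ of $H_\eps$. The trajectory $\hat\gamma$ is not
contained in the interior of $W$, so it differs from $\hat x$, and
\[
\int_\R f_t(\gamma(t))\,dt\leq m(\eps).
\]
The integrand is non-negative and uniformly continuous, so it tends to zero as
$t\to\pm\infty$. The two limit sets of $\hat\gamma$ are therefore invariant
subsets of $W$, and hence equal $\hat x$. Thus $\gamma$ is homoclinic to $x$.
Finally, $\hat x$ lies in the closure of $\hat\gamma$, and so in the closure of
$\bigcup\hat z_i$. Since the interval was arbitrary, the theorem follows.

\begin{proof}[Proof of Lemma \ref{lem:main}]
Assume the contrary. By lower semicontinuity there is a continuous function
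$0\leq\phi\leq m_k$ with integral greater than $2C$. Choose
$\eps_*\in(\eps_-,\eps_+)$ and $\theta>0$ such that the integrals of $\phi$ over
$[\eps_-,\eps_*]$ and over $[\eps_*,\eps_+]$ both exceed $C+3\theta$. All orbits
below are $k$-periodic and lie in the class $\cl{x}^l$.

\emph{Step 1: the continuation maps.}
Consider a partition $\eps_+=\eps_0>\eps_1>\dots>\eps_N=\eps_-$ containing
$\eps_*=\eps_{i_*}$, and set $h_i=\eps_{i-1}-\eps_i$. The datum
\[
\big(j_0,\ H_{\eps_{i-1}-h_i\rho(s)}\,dt\big)
\]
from $H_{\eps_{i-1}}$ to $H_{\eps_i}$ has curvature $-h_i\rho'(s)f\leq0$. Perturb
the $H_{\eps_i}$ to regular Hamiltonians $G_i$, and these data to regular data
with matrices $\Phi_i$. Let $S$ and $Q$ be given by Proposition
\ref{prop:rotation} for $G=H_{\eps_*}$ and $G'=G_{i_*}$. Near each central orbit
$G_i$ has exactly one orbit, which has the same parity and which we denote by
the same symbol. Call an orbit of $G_i$ \emph{odd} if its parity differs from
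that of the central orbits.

We claim that there is $\eta\in(0,\theta)$ such that, once the mesh and the
perturbations are small enough, a solution $u$ of the $i$th datum with
$E(u)<\eta$ has the following properties.
\begin{itemize}
\item[(1)] If $u$ starts at a central orbit, it is the unique solution close to
  the constant one.
\item[(2)] If $u$ starts at an odd orbit, then
  $\int_0^kf_t(u(s,t))\,dt\geq\phi(\eps_i)-\theta/d$ for all $s$.
\end{itemize}

Indeed, apply Lemma \ref{lem:small} to a Hamiltonian $H_\eps$. Choose $\kappa$ so
small that the $\kappa$-neighborhoods of the central orbits and of $Y_k(\eps)$
are pairwise disjoint, and that the integral of $f$ over any loop in the last
neighborhood exceeds $\phi(\eps)-\theta/(2d)$. The loops $u(s,\cdot)$ depend
continuously on $s$, so they all stay in one of these neighborhoods. If $u$
starts at an odd orbit, this must be the neighborhood of $Y_k(\eps)$. This gives
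(1) and (2) when $\eps_i$ is close to $\eps$, and the claim follows by the
compactness of $[\eps_-,\eps_+]$. Decreasing $\eta$, we may also assume that the
only solution counted by $S$ which starts at $x^l$ and has energy less than
$\eta$ is the one close to the rotation solution.

Now fix the partition, so fine that $h_i\max\phi<\eta$ and that the Riemann sums
$\sum h_i\phi(\eps_i)$ over $i\leq i_*$ and over $i>i_*$ both exceed $C+2\theta$.
Set $\delta=\eta/(4N+4)$. Then take the perturbations so small that each
curvature changes by at most $\delta$ in the norm $\int_Z\max_M|\cdot|$, and that
the exponents of $Q$ are at least $-C-\delta$. By \eqref{eq:energy}, a solution of
the $i$th datum satisfies
\begin{equation}
\label{eq:drop}
e(u)\geq E(u)+h_i\int_\R\rho'(s)\int_0^kf_t(u(s,t))\,dt\,ds-\delta ,
\end{equation}
and a solution counted by $S$ satisfies $e(u)\geq E(u)-\delta$.

In particular, all exponents of $\Phi_i$ are at least $-\delta$. In the rows of
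odd orbits they are at least $h_i(\phi(\eps_i)-\theta/d)-\delta$. When
$E(u)<\eta$ this follows from \eqref{eq:drop} and (2), and otherwise from
\eqref{eq:drop} and $h_i\max\phi<\eta$.

Set $\Phi^+=\Phi_1\cdots\Phi_{i_*}$ and $\Phi^-=\Phi_{i_*+1}\cdots\Phi_N$. Each
factor preserves parity. Therefore, up to an error of $\delta$ for each factor,
all exponents of $\Phi^\pm$ are non-negative and those in the rows of odd orbits
exceed $C+\theta$.

\emph{Step 2: the contradiction.}
By Proposition \ref{prop:rotation},
\begin{equation}
\label{eq:sandwich}
\Phi^+(S-\mathbf 1)\Phi^-=D\,\Phi^+Q\,\Phi^-+\Phi^+Q\,\Phi^-D .
\end{equation}
We compare the $(x^l,x^l)$-entries of the two sides.

In the first term on the right, $D$ takes $x^l$ to odd orbits, so $\Phi^+$ is
applied to odd orbits. In the second, $\Phi^+Q$ takes $x^l$ to odd orbits, so
$\Phi^-$ is applied to odd orbits. In both cases the exponents are at least
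\[
(C+\theta)-C-(N+1)\delta=\theta-\eta/4>\eta/2 .
\]

On the left, a term with exponent at most $\eta/2$ comes from a chain of
solutions of total energy at most $\eta/2+(N+1)\delta<\eta$. By (1) and the
choice of $\eta$, there are only two such chains starting at $x^l$. One consists
of almost constant solutions. The other contains in addition the solution close
to the rotation solution. The exponents of both chains are close to zero when
the perturbations are small, because $f$ vanishes near $\hat x$.

If $q>1$, the second chain ends at a shift of $x^l$ different from $x^l$, so only
the first contributes. If $q=1$, both contribute, but their elements of
$\pi_1(M)$ differ by a conjugate of the loop $x$, which is non-contractible. In
either case there is no cancellation, and the entry on the left has a non-zero
term with exponent at most $\eta/2$. This contradicts \eqref{eq:sandwich}.
\end{proof}

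\subsection{Proof of Theorem \ref{thm:generic}}
We repeatedly compose $\varphi_H$ with a small Hamiltonian diffeomorphism
supported in a ball; this amounts to a small change of $H$. The following lemma
is of a well-known type, cf.\ \cite{Ze}, and we include a proof.

\begin{Lemma}
\label{lem:hyp}
Let $x$ be a simple periodic orbit of $H$ which is non-contractible, or has
period greater than one. Then $H$ is a limit of Hamiltonians having a simple
hyperbolic periodic orbit with the same property.
\end{Lemma}

\begin{proof}
Let $q$ be the period of $x$ and let $F$ be the germ of $\varphi_H^q$ at $x(0)$.
Perturbing $dF$, we may assume that the multipliers
$\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$ satisfy no relation
$\prod\lambda_j^{m_j}=1$ with $0\neq m\in\Z^n$. If none of them is on the unit
circle, we are done.

Otherwise, let $E^c\oplus E^h$ be the splitting into the elliptic and hyperbolic
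subspaces. In suitable Darboux coordinates, $F$ agrees to any prescribed finite
order with its Birkhoff normal form. This is the composition of $dF$ with the
time-one map of a polynomial in the quadratic integrals of $dF$. Cutting off the
remainder in a small ball by means of a generating function is a perturbation
which is small with as many derivatives as we like. So we may assume that $F$
equals its normal form. Then $F$ preserves $E^c$ and acts there in action-angle
coordinates by $(I,\vartheta)\mapsto(I,\vartheta+\alpha(I))$.

Fix a small $I^0$ with positive components. Composing $F$ with a small rotation
of $E^c$, we arrange that the components of $\alpha(I^0)$ are non-integer
fractions whose denominator is a large prime $P$. A point of the torus
$\{I=I^0\}$ then has minimal period $P$ under $F$. At this point $dF^P$ is the
direct sum of a hyperbolic map of $E^h$ and a shear
$(I,\vartheta)\mapsto(I,\vartheta+BI)$. Composing the shear with
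$(I,\vartheta)\mapsto(\nu I,\nu^{-1}\vartheta)$, for $\nu\neq1$ close to one,
makes the point hyperbolic. Its orbit has minimal period $qP$ and class
$\cl{x}^P$. If $\cl{x}\neq1$, this class is trivial for at most one prime $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $x$ be as in Theorem \ref{thm:homoclinic}. By that theorem, an arbitrarily
small perturbation of $H$ creates an orbit $\gamma$ homoclinic to $x$. Take a
ball around $\gamma(0)$ containing no other point $\gamma(j)$ or $x(j)$,
$j\in\Z$. Compose $\varphi_H$ on the left with a small Hamiltonian
diffeomorphism $g$ supported in this ball and fixing $\gamma(0)$. The orbit
remains homoclinic. At $\gamma(0)$ its stable subspace is unchanged and its
unstable subspace is moved by $dg$. Both subspaces are Lagrangian, so we can make
them transverse. Transverse homoclinic orbits persist under perturbations. Hence,
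on any open set of Hamiltonians over which $x$ continues as a hyperbolic orbit,
it has a transverse homoclinic orbit on an open and dense subset.

Countably many such continuations, over open sets $\mathcal V_j$, account for all
pairs $(H,x)$. Let $\mathcal V_j'\subset\mathcal V_j$ be the open and dense
subsets just found. Then
$\bigcap_j\big(\mathcal V_j'\cup(\HH\setminus\overline{\mathcal V_j})\big)$ is
residual, which proves (i).

Let $\mathcal U$ be the open set of Hamiltonians with a simple hyperbolic
non-contractible orbit $x$ possessing a transverse homoclinic orbit $\gamma$. By
Lemma \ref{lem:hyp} and the above, it is dense among the Hamiltonians with a
non-contractible periodic orbit. The same reasoning justifies Remark
\ref{rmk:entropy}. For $H\in\mathcal U$ the entropy is positive by the
Birkhoff--Smale theorem, and it remains to count orbits.

Let $a$ be the loop $x$, based at $x(0)$. Let $b$ be a long segment of $\gamma$
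with integer end times and both ends close to $x(0)$, closed up by short paths.
The orbits of $x(0)$ and $\gamma(0)$ form a hyperbolic set. By the shadowing
lemma, \cite[Sect.\ 18.1]{KH}, every word in $a$ and $b$ is shadowed by a
periodic orbit. Its period is the duration of the word and its free homotopy
class is that of the word. At integer times, this orbit visits a fixed small
neighborhood of $\gamma(0)$ once during each letter $b$ and never during a letter
$a$. So the cyclic word can be read off from the orbit.

Consider the words $a^jbwb$, where $w\in\{a,b\}^m$ and $j>m$. The run $a^j$ is the
unique longest run of $a$'s. Thus the corresponding orbit is simple and
determines $w$. Since $a\neq1$ in $\pi_1(M)$, for each $w$ at least one of the
choices $j=m+1$ and $j=m+2$ gives a non-contractible orbit. We obtain $2^m$ simple
non-contractible orbits of period $O(m)$, which proves (ii).

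In (iii), we again have a transverse homoclinic orbit on an open and dense
subset, and now $a$ has duration one. Given $k$, take $m=\lfloor\beta k\rfloor$
and choose $j$ so that the word has duration $k$. If $\beta>0$ is small and $k$ is
large, then $j>m$, and the homology class $k[x]+O(m)$ of the orbit is non-zero.
This yields $2^m$ simple non-contractible orbits of period exactly $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}
The function $c\mapsto\chi(H,(-\infty,c),\ff)$ is constant on the open
$r$-neighborhood of each end point of $I$, and its two values differ by
$\chi(H,I,\ff)$. So it is non-zero on one of these neighborhoods, say $U$. It
suffices to prove that for every $k$ and every $c\in U$ there are orbits
$z_\pm\in\PP_k(H,\ff^k)$ with
\begin{equation}
\label{eq:straddle}
\tA_H(z_-)\leq kc\leq\tA_H(z_+)\quad\text{and}\quad
\tA_H(z_+)-\tA_H(z_-)\leq L .
\end{equation}
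Indeed, the augmented actions of the orbits in $\PP_k(H,\ff^k)$ then cut the
interval $kU$, which has length $2rk$, into pieces of length at most $L$. So at
least $2rk/L-1$ of these values lie in $kU$. They do not come from iterates of
orbits in $\PP_1(H,\ff)$, because $U$ is disjoint from $\tS(H,\ff)$.

Fix $k$, $c$ and a small $\delta>0$. Let $G\in\HH$ be a small perturbation of $H$
whose $k$-periodic orbits are all non-degenerate. Let $G'$, $S$ and $Q$ be as in
Proposition \ref{prop:rotation} for the class $\ff^k$, and identify the orbits of
$G'$ with the nearby orbits of $G$.

For an element of $\Lambda$, let $\tau$ be the sum of the coefficients of $gT^0$
over all $g$ in the conjugacy class $\ff$. Then $\tau(\xi\xi')=\tau(\xi'\xi)$, and
$\tau(1)=0$ because $\ff\neq1$. For a square matrix $X$, set
\[
\str X=\sum_z(-1)^{\mu(z)}\tau(X_{zz}).
\]
If $X$ and $X'$ both reverse parity, then $\str(XX')=-\str(X'X)$.

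Let $P$ be the diagonal matrix with $P_{zz}=1$ when $\tA_G(z)<kc$ and $P_{zz}=0$
otherwise. Then $\str P=0$, and Proposition \ref{prop:rotation} gives
\begin{equation}
\label{eq:trace}
\str(PS)=\str(PDQ)+\str(PQD)=\str\big((PD-DP)Q\big).
\end{equation}

Let us compute the left-hand side. A solution counted by $S$ with $e(u)=0$ has
small energy. By Lemma \ref{lem:small}, it is the unique solution close to some
rotation solution. If it contributes to a diagonal entry, then it starts at $y^k$
for a one-periodic orbit $y$, and $[u]\in\cl{y}$. Conversely, each $y$ with
$y^k\in\PP_k(G,\ff^k)$ gives one such solution. Its exponent is exactly zero,
being the area of a torus homotopic to the rotation solution. By Lemma
\ref{lem:sign},
\[
\str(PS)=\sum_{y\in\PP_1(G,\ff),\ \tA_G(y)<c}(-1)^{\mu(y)}
=\pm\chi(H,(-\infty,c),\ff)\neq0 .
\]

By \eqref{eq:trace}, the product $(PD-DP)Q$ has a term with exponent zero. The
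exponents of $Q$ are at least $-\|G\|-\delta$, so some entry of $PD-DP$ has a term
with exponent at most $\|G\|+\delta$. In other words, there is a Floer trajectory
of index one, with $0<e(u)\leq\|G\|+\delta$, joining an orbit with $\tA_G<kc$ to
an orbit with $\tA_G\geq kc$ in one direction or the other.

Cap the two orbits compatibly with this trajectory. Their actions then differ by
$e(u)$. Their mean indices differ by at most $2n+1$, since $|\Delta-\mu|\leq n$.
Hence their augmented actions for $G'$ differ by at most
$\|G\|+\delta+|\lambda|(n+\frac12)$. Letting $\delta\to0$ and $G,G'\to H$, and
passing to a convergent subsequence of orbits, we obtain \eqref{eq:straddle}.
\qed

\end{document}
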